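\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\fka}{\mathfrak{a}}
\newcommand{\fkn}{\mathfrak{n}}
\newcommand{\fkp}{\mathfrak{p}}
\newcommand{\fkq}{\mathfrak{q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\RN}{\mathrm{N}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\bs}{\backslash}
\newcommand{\ov}{\overline}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
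\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Theta functions and exceptional eigenvalues of thin Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the analogue of Selberg's eigenvalue conjecture fails for thin subgroups of Bianchi groups. Let $\Gamma$ be a geometrically finite group in the kernel of Kubota's symbol on a fixed congruence subgroup, with critical exponent $\delta>3/2$. Then the congruence covers of $\Gamma\bs\BH^3$ of large prime level have new $L^2$-eigenvalues $s(2-s)$ with $s$ tending to $\delta-1/2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article constructs exceptional Laplace eigenvalues on the congruence covers of hyperbolic $3$-manifolds of infinite volume. Selberg (\cite{Se}) conjectured that the congruence covers of the modular surface have no such eigenvalues apart from $0$. Gamburd (\cite{Ga}) and Bourgain--Gamburd--Sarnak (\cite{BGS}) extended Selberg's spectral gap theorem to thin subgroups of $\SL_2(\BZ)$, that is, to Zariski dense subgroups of infinite index. Jakobson and Naud (\cite{JN}) then formulated a version of Selberg's conjecture for such groups.

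\subsection{The conjecture of Selberg and Jakobson--Naud.}
Let $K$ be an imaginary quadratic field with ring of integers $\CO$, and let $\BH$ be hyperbolic $3$-space. Let $\Gamma\subset\SL_2(\CO)$ be a torsion-free geometrically finite group with critical exponent $\delta\in[0,2]$, and put $X=\Gamma\bs\BH$. We write $\Delta$ for the non-negative Laplacian. By Lax--Phillips (\cite{LP}), the spectrum of $\Delta$ on $L^2(X)$ meets $[0,1)$ in finitely many eigenvalues of finite multiplicity. They are called {\em exceptional}, and we write them as
$$s(2-s),\qquad 1<s\leq 2.$$
They exist exactly when $\delta>1$, and the largest $s$ is then $\delta$ (\cite{Su}).

For a non-zero ideal $\fkq\subset\CO$, let $\SL_2(\CO,\fkq)$ be the principal congruence subgroup, and set
$$\Gamma(\fkq)=\Gamma\cap\SL_2(\CO,\fkq),\qquad \Gamma_0(\fkq)=\bigl\{\mat abcd\in\Gamma: c\in\fkq\bigr\}.$$
The corresponding covers of $X$ are $X(\fkq)$ and $X_0(\fkq)$. As in \cite{CMN}, an eigenvalue of a finite cover is {\em new} if its multiplicity there exceeds its multiplicity on $X$. Equivalently, it has an eigenfunction with mean zero on every fiber over $X$.

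Selberg's conjecture over $K$ says that if $\Gamma$ is a congruence subgroup, then $0$ is the only exceptional eigenvalue of $X(\fkq)$. For a non-elementary convex cocompact subgroup of $\SL_2(\BZ)$, Jakobson and Naud conjectured that the resonances of the cover of prime level $q$ in a half-plane $\mathrm{Re}(s)\geq\sigma>\delta/2$ are finite in number and independent of $q$. Exceptional eigenvalues correspond to resonances in such a half-plane. The three-dimensional counterpart of the $L^2$-part of their conjecture is therefore the following.

\begin{ques}\label{ques}
Let $\Gamma\subset\SL_2(\CO)$ be geometrically finite, of infinite index, with $\delta>1$. Is it true that $X(\fkp)$ has no new exceptional eigenvalue for all but finitely many primes $\fkp$?
\end{ques}

The known results point towards a positive answer. There is a spectral gap which is uniform in the level; see Sarkar (\cite{Sa}) and the references there. When $\delta$ is large, explicit gaps were found by Gamburd (\cite{Ga}) and Calder\'on--Magee (\cite{CM}) for surfaces, and by Magee (\cite{Ma}) in higher dimensions. Lutsko (\cite{Lu}) gives upper bounds for the number of exceptional eigenvalues. For random covers of a convex cocompact surface, Calder\'on--Magee--Naud (\cite{CMN}) proved that with probability tending to one there is no new resonance in a given compact subset of $\mathrm{Re}(s)>\delta/2$.

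The condition on the index is needed because of Kubota's theta functions (\cite{Ku2}). They give exceptional eigenvalues on certain non-congruence subgroups of finite index, and on the congruence covers of these. They are not square integrable on a quotient of infinite volume.

\subsection{Main results.}
The answer to Question \ref{ques} is negative. After passing to a subgroup of bounded index, it is negative for every group with $\delta>3/2$.

\begin{thm}\label{thm main}
There is a torsion-free subgroup $\Lambda$ of finite index in $\SL_2(\CO)$ with the following property. Let $\Gamma\subset\Lambda$ be geometrically finite with $\delta>3/2$. Then for every prime $\fkp$ of large enough norm, $X(\fkp)$ has a new exceptional eigenvalue $s_\fkp(2-s_\fkp)$ of multiplicity at least $(\RN\fkp-1)/2$, and
$$\lim_{\RN\fkp\to\infty}s_\fkp=\delta-\tfrac12 .$$
\end{thm}

We deduce this from a more precise statement. Let $n\geq2$ be such that $K$ contains the group $\mu_n$ of $n$-th roots of unity; the value $n=2$ is always allowed. Put $N=n^3$. {\em Kubota's symbol} is the character of $\SL_2(\CO,N)$ defined by the $n$-th power residue symbol:
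\begin{equation}\label{eqn kappa}
\kappa\mat abcd=\leg cd_n\quad\text{if }c\neq0,\qquad \kappa\mat ab0d=1 .
\end{equation}
Choose integral ideals $\fka_1,\dots,\fka_m$, prime to $n$, which represent the ideal classes of $K$. Set
\begin{equation}\label{eqn Lambda}
\fkn=N\fka_1\cdots\fka_m,\qquad \Lambda=\SL_2(\CO,\fkn)\cap\ker\kappa .
\end{equation}
For $\fkq$ prime to $\fkn$, we define a character of $\Gamma_0(\fkq)$ by $\chi_\fkq\mat abcd=\leg d\fkq_n$.

\begin{thm}\label{thm general}
Let $\Gamma\subset\SL_2(\CO,\fkn)$ be geometrically finite. Let $f\neq0$ be a smooth function on $\BH$, and let $s$ be a real number, such that
\begin{itemize}
\item[(i)] $f(\gamma z)=\kappa(\gamma)^{-1}f(z)$ for $\gamma\in\Gamma$, and $|f|\in L^2(X)$;
\item[(ii)] $\Delta f=s(2-s)f$ with $2-\frac1n<s\leq2$.
\end{itemize}
Then there is an integer $B\geq 1$ with the following property. For every $\epsilon>0$ and every ideal $\fkq$ prime to $B\fkn$ of large enough norm, $X(\fkq)$ has a new exceptional eigenvalue $s'(2-s')$ with
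$$\Bigl|s'-\Bigl(s-1+\frac1n\Bigr)\Bigr|<\epsilon .$$
It has an eigenfunction $h$ with mean zero on the fibers over $X$ which satisfies $h(\gamma z)=\chi_\fkq(\gamma)^{-1}h(z)$ for $\gamma\in\Gamma_0(\fkq)$.
\end{thm}

\begin{remark}
If $\Gamma\subset\Lambda$, every exceptional eigenvalue of $X$ with $s>2-\frac1n$ may be used. Besides $\delta-\frac12$, we thus obtain the limit $\delta-\frac34$ for $K=\BQ(\sqrt{-1})$, and the limits $\delta-\frac23$ and $\delta-\frac56$ for $K=\BQ(\sqrt{-3})$, whenever these numbers exceed $1$.
\end{remark}

\begin{remark}
When $n=2$ and $\Gamma$ is a congruence subgroup, the quadratic theta function satisfies (i) and has $s=3/2$. This is the endpoint excluded in (ii), so it leads to no conflict with Selberg's conjecture over $K$.
\end{remark}

\begin{remark}
The results have the following limits. The conjecture of Jakobson and Naud is stated for surfaces, and we prove nothing about it; we treat only its three-dimensional counterpart. We obtain no information when $\delta\leq 3/2$. We do not show that $\delta-\frac12$ is the largest limit of new parameters. Finally, new eigenvalues are counted with multiplicity: $s_\fkp(2-s_\fkp)$ is absent from the spectrum of $X$ for large $\fkp$ unless $\delta-\frac12$ happens to be an eigenvalue parameter of $X$, and we do not exclude this coincidence.
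\end{remark}

\subsection{Some applications.}
In this subsection $n=2$, and $\Lambda$ is the group \eqref{eqn Lambda}. We first note that the counterexamples include free groups without cusps.

\begin{cor}\label{cor free}
Every non-empty open interval $I\subset(\frac34,1)$ admits a convex cocompact free group $\Gamma\subset\SL_2(\CO)$ such that, for all large primes $\fkp$, the manifold $X(\fkp)$ has a new eigenvalue in $I$ of multiplicity at least $\frac13[\Gamma:\Gamma(\fkp)]^{1/3}$.
\end{cor}

\begin{proof}
By a theorem of Bowen (\cite{Bo}), the critical exponents of the convex cocompact free subgroups of any lattice in $\SL_2(\BC)$ are dense in $(0,2)$. The function $\delta\mapsto(\delta-\frac12)(\frac52-\delta)$ maps $(\frac32,2)$ onto $(\frac34,1)$. Now apply Theorem \ref{thm main} to a suitable subgroup of $\Lambda$, and use $[\Gamma:\Gamma(\fkp)]\leq\RN\fkp^3$.
\end{proof}

In particular, a bound $s\leq s_0$ for new eigenvalues with $s_0$ independent of $\Gamma$, of the type proved in \cite{Ga} and \cite{Ma}, cannot hold in dimension three with $s_0<3/2$. The same eigenvalues also appear on covers of Hecke type.

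\begin{cor}
Let $\Gamma$ be as in Theorem \ref{thm main}. For large primes $\fkp$, the cover $X_0(\fkp^2)$ has a new exceptional eigenvalue whose parameter tends to $\delta-\frac12$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm general} with $s=\delta$ and $\fkq=\fkp^2$. The character $\chi_{\fkp^2}$ is trivial.
\end{proof}

Our last application rules out square-root cancellation in quadratic character sums over $\Gamma_0(\fkp)$. Note that $\delta-\frac12>\frac\delta2$.

\begin{cor}
Let $\Gamma$ be as in Theorem \ref{thm main} and let $1<a<\delta-\frac12$. For every large prime $\fkp$ and almost every $z\in\BH$, the sum
$$S(T)=\sum_{\gamma\in\Gamma_0(\fkp),\ \dist(z,\gamma z)\leq T}\chi_\fkp(\gamma)$$
is not $O(e^{aT})$ as $T\to\infty$.
\end{cor}

\begin{proof}
Take $h$ and $s'>a$ from Theorem \ref{thm general}. Since $h$ is real analytic, we may assume $h(z)\neq0$. Let $R(\sigma)=(\Delta-\sigma(2-\sigma))^{-1}$ act on the $\chi_\fkp$-equivariant functions which are square integrable on $X_0(\fkp)$. For $\mathrm{Re}(\sigma)>2$ its kernel is
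$$\sum_{\gamma\in\Gamma_0(\fkp)}\chi_\fkp(\gamma)G_\sigma(\dist(w,\gamma z)),\qquad G_\sigma(r)=\frac{e^{-(\sigma-1)r}}{4\pi\sinh r}.$$
Let $P(\sigma)$ be this sum at $w=z$, with the term $\gamma=1$ omitted. In dimension three, evaluation at a point is bounded on the domain of $\Delta$. Hence the kernel $k$ of $R(3)$, viewed as a function of $w$, is square integrable. Put $\ell=\sigma(2-\sigma)+3$. Evaluating the identity $R(\sigma)-R(3)=\ell R(3)(1+\ell R(\sigma))R(3)$ at $(z,z)$ gives
$$P(\sigma)-P(3)+\frac{3-\sigma}{4\pi}=\ell\pair{k,k}+\ell^2\pair{R(\sigma)k,k}.$$
The right hand side is meromorphic for $\mathrm{Re}(\sigma)>1$. It has a pole at $s'$, because $\pair{h,k}=h(z)/(s'(2-s')+3)\neq0$. If $S(T)=O(e^{aT})$, then partial summation shows that $P$ is holomorphic for $\mathrm{Re}(\sigma)>a$. This is a contradiction.
\end{proof}

\subsection{Outline of proof.}
Let $\theta$ be Kubota's theta function. Its eigenvalue parameter is $t=1+\frac1n$. Up to a truncation in the cusps, our test function is
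$$F_\fkq(z)=f(z)\,\theta(g_\fkq z),\qquad g_\fkq=\mat\alpha001,$$
where $\alpha$ generates $\fkq$ up to a bounded ideal. Although $\theta$ belongs to a non-congruence group, the power reciprocity law shows that $F_\fkq$ lives on the congruence cover $X(\fkq)$.

This function is not an eigenfunction, so we study its spectral measure. The measure is determined by the correlation of the values of $F_\fkq$ at two points at distance $r$. As $\fkq$ grows, the equidistribution of Hecke points makes the two factors of $F_\fkq$ independent. The correlation therefore tends to the product of the spherical functions with parameters $s$ and $t$. This product decays at the same rate as the spherical function with parameter $s+t-2$. If $s+t-2>1$, such a rate is possible only when there is spectrum near that parameter.

Two of the ingredients come from earlier work. The last step reflects Naimark's theorem (\cite{Na}) that the tensor product of two complementary series of $\SL_2(\BC)$ may contain a third one. The use of Hecke points to produce tensor products in the automorphic spectrum is due to Burger and Sarnak (\cite{BS}). In our situation one factor lives on a quotient of infinite volume, which has no Hecke operators, and the other factor is metaplectic.

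\subsection{Structure of this paper.}
Section 2 contains notation and a lemma on spectral measures. Section 3 recalls the theta function and finds the level of its dilates. In \S4 we prove the two theorems, assuming a limit formula (Proposition \ref{prop limit}). That formula is proved in \S5.

\section{Spherical means and notations}

We use the upper half-space model $\BH=\{(x,y):x\in\BC,\ y>0\}$, on which $G=\PGL_2(\BC)$ acts by isometries. The group $\SL_2(\CO,N)$ is torsion-free. We identify it and its subgroups with their images in $G$.

For $r>0$, let $M_rF(z)$ be the mean of a function $F$ over the sphere of radius $r$ about $z$, and let $M_0$ be the identity. For $\lambda\geq0$, the spherical function of eigenvalue $\lambda$ is
$$\varphi_\lambda(r)=\frac{\sin(r\sqrt{\lambda-1})}{\sqrt{\lambda-1}\,\sinh r}.$$
On any complete hyperbolic $3$-manifold, $M_r$ is the function $\varphi_\Delta(r)$ of the Laplacian; this is Kirchhoff's formula for the wave equation. Thus a square integrable function $F$ with spectral measure $\nu_F$ satisfies
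\begin{equation}\label{eqn mean}
\pair{M_rF,F}=\int_{[0,\infty)}\varphi_\lambda(r)\,d\nu_F(\lambda).
\end{equation}

For fixed $r>0$, the function $\lambda\mapsto\varphi_\lambda(r)$ is continuous and tends to $0$ at infinity. It is positive and decreasing on $[0,1]$, and $|\varphi_\lambda(r)|\leq\varphi_1(r)$ for $\lambda\geq1$. For $1<s\leq2$ we have
\begin{equation}\label{eqn asymp}
\varphi_{s(2-s)}(r)=\frac{\sinh((s-1)r)}{(s-1)\sinh r}\sim\frac{e^{(s-2)r}}{s-1},\qquad r\to\infty .
\end{equation}

Let $I=(a,b)$ with $0<a<b<1$. We denote by $\CC_I$ the set of functions on $(0,\infty)$ of the form $r\mapsto\int\varphi_\lambda(r)\,d\nu(\lambda)$, where $\nu$ is a positive measure on $[0,\infty)$ of mass at most $2$ with $\nu(I)=0$.

\begin{lem}\label{lem spectral}
\begin{itemize}
\item[(1)] The pointwise limit of a sequence in $\CC_I$ lies in $\CC_I$.
\item[(2)] Let $s,t\in(1,2]$ and $u=s+t-2$. If $u>1$ and $u(2-u)\in I$, then the product $\varphi_{s(2-s)}\varphi_{t(2-t)}$ does not lie in $\CC_I$.
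\end{itemize}
\end{lem}

\begin{proof}
(1) After passing to a subsequence, the measures converge vaguely to a measure $\nu$ of mass at most $2$. We have $\nu(I)=0$ because $I$ is open. The integrals converge to $\int\varphi_\lambda(r)\,d\nu(\lambda)$ because the integrand is continuous and vanishes at infinity.

(2) Call the product $\Phi$. By \eqref{eqn asymp}, it is asymptotic to a positive multiple of $\varphi_{u(2-u)}$. Since $a<u(2-u)<b$, we get
$$\varphi_a(r)/\Phi(r)\to\infty,\qquad \varphi_b(r)/\Phi(r)\to0,\qquad r\to\infty.$$
Suppose that $\Phi\in\CC_I$, with measure $\nu$. If $\nu([0,a])=0$, then $\Phi\leq2\varphi_b$. If $\nu([0,a])>0$, we use $\Phi\geq\nu([0,a])\varphi_a-2\varphi_b$. In either case the inequality fails for large $r$.
\end{proof}

\section{The theta function and its dilates}

\subsection{Kubota's theta function.}
The following theorem is due to Kubota (\cite{Ku1}, \cite{Ku2}). See also \cite{BMS} for the first part and \cite{KP} for the second. We put $Y=\SL_2(\CO,N)\bs\BH$.

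\begin{thm}\label{thm Kubota}
\begin{itemize}
\item[(1)] The formula \eqref{eqn kappa} defines a non-trivial homomorphism $\kappa:\SL_2(\CO,N)\to\mu_n$.
\item[(2)] There is a smooth function $\theta\neq0$ on $\BH$ with $|\theta|\in L^2(Y)$ such that
$$\theta(\gamma z)=\kappa(\gamma)\theta(z)\quad\text{for }\gamma\in\SL_2(\CO,N),\qquad \Delta\theta=t(2-t)\theta,\quad t=1+\tfrac1n .$$
\end{itemize}
\end{thm}

Since the level varies in the literature, we recall why (2) holds at our level $N$.

\begin{proof}[Proof of {\rm(2)}]
Let $U$ be the group of translations by $N\CO$, which is the stabilizer of $\infty$. For $\mathrm{Re}(\sigma)>2$ consider
$$E(z,\sigma)=\sum_{\gamma\in U\bs\SL_2(\CO,N)}\kappa(\gamma)^{-1}y(\gamma z)^\sigma .$$
It transforms by $\kappa$, and it is a linear combination of Eisenstein series for the lattice $\ker\kappa$. Hence it is meromorphic in $\sigma$, its poles in $(1,2]$ are simple, and the residues there are square integrable eigenfunctions (\cite[Chapter 6]{EGM}, where the variable is $\sigma-1$). Its constant term at $\infty$ is
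$$y^\sigma+\frac{\pi\,D(\sigma)}{(\sigma-1)\,\vol(\BC/N\CO)}\,y^{2-\sigma},\qquad
D(\sigma)=\sum_{0\neq c\in N\CO}|c|^{-2\sigma}\sum_{d\in V_c}\leg cd_n^{-1},$$
where $V_c$ is the kernel of $(\CO/Nc)^\times\to(\CO/N)^\times$.

The inner summand is a character of $V_c$, so the inner sum is $0$ or $\#V_c$. We have $|c|^{2-\epsilon}\ll_\epsilon\#V_c\ll|c|^2$. The character is trivial when $c=(Nb)^n$ with $b\in\CO$. Conversely, if it is trivial, then $K(c^{1/n})$ lies in the ray class field modulo $N$. By Kummer theory we then have $c=c_0b^n$, with $c_0$ in a fixed finite set and $b$ in a fixed fractional ideal.

It follows that $D$ has non-negative coefficients and the same abscissa of convergence as $\sum_b|b|^{n(2-2\sigma)}$, namely $t=1+\frac1n$. By Landau's theorem $D$ is singular at $t$. So $E$ has a pole there, and we let $\theta$ be the residue.
\end{proof}

\subsection{Dilation.}
Let $\fkq$ be an ideal prime to $\fkn$. Choose $i$ and $\alpha\in\CO$ with $\fkq\fka_i=(\alpha)$, and put
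$$g_\fkq=\mat\alpha001\in\PGL_2(K).$$

\begin{lem}\label{lem dilate}
Let $\gamma=\mat abcd\in\SL_2(\CO,\fkn)$ with $c\in\fkq$. Then $g_\fkq\gamma g_\fkq^{-1}\in\SL_2(\CO,N)$, and
$$\kappa(g_\fkq\gamma g_\fkq^{-1})=\kappa(\gamma)\leg d\fkq_n^{-1}.$$
\end{lem}

\begin{proof}
We have $g_\fkq\gamma g_\fkq^{-1}=\mat a{\alpha b}{c/\alpha}d$ and $c\in\fkq\fkn\subset\alpha N\CO$. This gives the first assertion. If $c=0$, then $d$ is a unit congruent to $1$ modulo $N$. So $d=1$, and both sides of the formula are $1$.

Let $c\neq0$. Then $\alpha$ and $d$ are prime to each other and to $n$, and
$$\kappa(\gamma)=\leg\alpha d_n\kappa(g_\fkq\gamma g_\fkq^{-1}).$$
Since $d\equiv1\pmod{n^3}$, Hensel's lemma shows that $d$ is an $n$-th power in $K_v$ for every $v\mid n$. The same is true at the infinite place, which is complex. The Hilbert symbols in the power reciprocity law are therefore trivial, and we obtain
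$$\leg\alpha d_n=\leg d\alpha_n=\leg d\fkq_n\leg d{\fka_i}_n=\leg d\fkq_n .$$
The last equality holds because $d\equiv1\pmod{\fka_i}$.
\end{proof}

\section{Test functions on congruence covers}

\subsection{The construction.}
Let $\Gamma$, $f$ and $s$ be as in Theorem \ref{thm general}, and normalize $f$ by $\int_X|f|^2=1$. The function $f$ is an exceptional eigenfunction for $\Gamma\cap\Lambda$, so this group has critical exponent greater than $1$. It is therefore non-elementary and preserves no circle, which means that it is Zariski dense in $\mathrm{Res}_{K/\BQ}\SL_2$. By strong approximation (\cite{We}, \cite{No}), its closure in $\prod_v\SL_2(\CO_v)$ is open. We can thus choose $B$ such that
$$\Gamma\cap\Lambda\longrightarrow\SL_2(\CO/\fkq)$$
is onto for every $\fkq$ prime to $B$.

From now on $\fkq$ is prime to $B\fkn$. Choose a subset $\CR_\fkq\subset\Gamma\cap\Lambda$ which maps bijectively onto $\SL_2(\CO/\fkq)$. It is a set of representatives both for $\Gamma(\fkq)\bs\Gamma$ and for $\Lambda(\fkq)\bs\Lambda$. We divide the volume form of $X(\fkq)$ by the degree $\#\CR_\fkq$, and we give $Y$ total volume one. We normalize $\theta$ by $\pair{\theta,\theta}_Y=1$.

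By a {\em truncation} of $\theta$ we mean a function $\vartheta=\eta\theta$, where $\eta:Y\to[0,1]$ is continuous with compact support. It is bounded and transforms by $\kappa$. For a fixed truncation we define
$$F_\fkq(z)=f(z)\,\vartheta(g_\fkq z).$$
By condition (i) and Lemma \ref{lem dilate},
\begin{equation}\label{eqn char}
F_\fkq(\gamma z)=\chi_\fkq(\gamma)^{-1}F_\fkq(z),\qquad\gamma\in\Gamma_0(\fkq).
\end{equation}
In particular $F_\fkq\in L^2(X(\fkq))$.

Let $L_\fkq\subset L^2(X(\fkq))$ be the space of functions which satisfy \eqref{eqn char} and have mean zero on the fibers over $X$. These conditions are defined by the deck group, so $L_\fkq$ is a closed subspace that reduces $\Delta$. We introduce the averages
\begin{align*}
A_\fkq(z)&=\frac1{\#\CR_\fkq}\sum_{\gamma\in\CR_\fkq}\vartheta(g_\fkq\gamma z),\\
H_\fkq(z,w)&=\frac1{\#\CR_\fkq}\sum_{\gamma\in\CR_\fkq}\vartheta(g_\fkq\gamma w)\,\ov{\vartheta(g_\fkq\gamma z)} .
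\end{align*}
Since $f$ is invariant under $\Gamma\cap\Lambda$, the mean of $F_\fkq$ on the fibers is $fA_\fkq$. It vanishes if $\chi_\fkq$ is non-trivial on $\Gamma_0(\fkq)$. In all cases, therefore,
$$F_\fkq^\circ:=F_\fkq-fA_\fkq\in L_\fkq .$$

The proof of the next proposition is postponed to \S5.

\begin{prop}\label{prop limit}
Fix a truncation $\vartheta$ and two points $z,w\in\BH$ at distance $r\geq0$. As $\RN\fkq\to\infty$, we have
$$A_\fkq(z)\longrightarrow0,\qquad H_\fkq(z,w)\longrightarrow\pair{M_r\vartheta,\vartheta}_Y .$$
\end{prop}

\begin{cor}\label{cor limit}
For every $r\geq0$,
$$\lim_{\RN\fkq\to\infty}\pair{M_rF^\circ_\fkq,F^\circ_\fkq}=\varphi_{s(2-s)}(r)\,\pair{M_r\vartheta,\vartheta}_Y .$$
\end{cor}

\begin{proof}
Let $\CD$ be a fundamental domain for $\Gamma$. The union of the sets $\gamma\CD$, $\gamma\in\CR_\fkq$, is a fundamental domain for $\Gamma(\fkq)$. The operator $M_r$ commutes with the orthogonal projection given by the mean on the fibers. Hence
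$$\pair{M_rF^\circ_\fkq,F^\circ_\fkq}
=\int_\CD\int_{\dist(w,z)=r}f(w)\ov{f(z)}\,\Bigl(H_\fkq(z,w)-A_\fkq(w)\ov{A_\fkq(z)}\Bigr)\,dw\,dz,$$
where $dw$ is the invariant probability measure on the sphere.

The expression in parentheses is bounded by $2\sup|\vartheta|^2$. The integral of $|f(w)f(z)|$ is $\pair{M_r|f|,|f|}\leq1$. By Proposition \ref{prop limit} and dominated convergence, the limit is
$$\pair{M_r\vartheta,\vartheta}_Y\int_\CD (M_rf)\,\ov f .$$
Finally, $M_rf=\varphi_{s(2-s)}(r)f$.
\end{proof}

\subsection{Proof of Theorem \ref{thm general}.}
Let $t=1+\frac1n$ and $u=s+t-2=s-1+\frac1n$. By condition (ii) we have $1<u<2$. Let $I=(a,b)$ be any interval with $0<a<u(2-u)<b<1$. We claim that the spectrum of $\Delta$ on $L_\fkq$ meets $I$ when $\RN\fkq$ is large.

Suppose that this fails along a sequence of ideals with $\RN\fkq\to\infty$. Fix a truncation $\vartheta$. The spectral measure of $F_\fkq^\circ$ vanishes on $I$. By Corollary \ref{cor limit} with $r=0$, its mass tends to $\pair{\vartheta,\vartheta}_Y\leq1$. By \eqref{eqn mean}, the function $r\mapsto\pair{M_rF_\fkq^\circ,F_\fkq^\circ}$ thus lies in $\CC_I$ for all but finitely many $\fkq$ in the sequence. Corollary \ref{cor limit} and Lemma \ref{lem spectral}(1) now show that
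$$r\longmapsto\varphi_{s(2-s)}(r)\,\pair{M_r\vartheta,\vartheta}_Y$$
lies in $\CC_I$.

This holds for every truncation. Let $\vartheta$ tend to $\theta$ in $L^2$. Then $\pair{M_r\vartheta,\vartheta}_Y$ tends to $\pair{M_r\theta,\theta}_Y=\varphi_{t(2-t)}(r)$. Applying Lemma \ref{lem spectral}(1) once more, we find that $\varphi_{s(2-s)}\varphi_{t(2-t)}\in\CC_I$. This contradicts Lemma \ref{lem spectral}(2), and the claim follows.

The manifold $X(\fkq)$ is geometrically finite, so its spectrum in $I$ consists of finitely many eigenvalues. Hence $L_\fkq$ contains an eigenfunction $h$ with eigenvalue in $I$. Since $I$ can be taken arbitrarily short, the theorem is proved. \qed

\subsection{Proof of Theorem \ref{thm main}.}
Take $n=2$, and let $\Lambda$ be the group \eqref{eqn Lambda}. If $\Gamma\subset\Lambda$, then $\kappa$ is trivial on $\Gamma$. The eigenfunction at the bottom of the spectrum of $X$ satisfies (i) and (ii) with $s=\delta$. Among the parameters of the new exceptional eigenvalues of $X(\fkp)$, let $s_\fkp$ be one closest to $\delta-\frac12$. By Theorem \ref{thm general}, it exists for large $\fkp$ and tends to $\delta-\frac12$.

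Its eigenfunctions with mean zero on the fibers form a non-zero representation of $\Gamma/\Gamma(\fkp)=\SL_2(\CO/\fkp)$ without invariant vectors. For large $\fkp$, every non-trivial irreducible representation of this group has dimension at least $(\RN\fkp-1)/2$. \qed

\section{Equidistribution of Hecke points}

\subsection{Proof of Proposition \ref{prop limit}.}
The group $\Lambda$ is not a congruence subgroup. We therefore use the equidistribution theorem in the form proved by Eskin and Oh, which applies to every arithmetic subgroup of a $\BQ$-simple group. For the group $\mathrm{Res}_{K/\BQ}\PGL_2$ it reads as follows.

\begin{thm}[\cite{EO}]\label{thm EO}
Let $\Lambda\subset\PGL_2(K)$ be an arithmetic subgroup. Let $g_j\in\PGL_2(K)$ be a sequence such that $\deg(g_j):=\#(\Lambda\bs\Lambda g_j\Lambda)$ tends to infinity. Then every bounded continuous function $\Psi$ on $\Lambda\bs G$ satisfies
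$$\frac1{\deg(g_j)}\sum_{x\in\Lambda\bs\Lambda g_j\Lambda}\Psi(x)\longrightarrow\int_{\Lambda\bs G}\Psi(x)\,dx,$$
where $dx$ is the invariant probability measure.
\end{thm}

Put $\Lambda_\fkq=\Lambda\cap g_\fkq^{-1}\Lambda g_\fkq$. The map $\gamma\mapsto\Lambda g_\fkq\gamma$ identifies $\Lambda_\fkq\bs\Lambda$ with $\Lambda\bs\Lambda g_\fkq\Lambda$. The matrices $\mat10c1$ with $c\in\fkn$ lie in $\Lambda$, and such a matrix can lie in $\Lambda_\fkq$ only if $c\in\fkq$. Thus $\deg(g_\fkq)\geq\RN\fkq$, and Theorem \ref{thm EO} applies to the elements $g_\fkq$. We use it for the functions
$$\Psi_1(x)=\vartheta(xz),\qquad\Psi_2(x)=\vartheta(xw)\,\ov{\vartheta(xz)}.$$
Both are bounded, continuous and left invariant under $\ker\kappa\supset\Lambda$.

For $j=1,2$, the function $\gamma\mapsto\Psi_j(g_\fkq\gamma)$ on $\Lambda$ is left invariant under $\Lambda_\fkq$. It is also left invariant under $\Lambda(\fkq)$, because $g_\fkq\Lambda(\fkq)g_\fkq^{-1}\subset\ker\kappa$ by Lemma \ref{lem dilate}. Its means over $\Lambda_\fkq\bs\Lambda$ and over $\Lambda(\fkq)\bs\Lambda$ agree, since both equal its mean over the cosets of $\Lambda_\fkq\cap\Lambda(\fkq)$. The mean over $\Lambda(\fkq)\bs\Lambda$ is $A_\fkq(z)$ for $j=1$ and $H_\fkq(z,w)$ for $j=2$. We conclude that
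$$A_\fkq(z)\longrightarrow\int_{\Lambda\bs G}\Psi_1(x)\,dx,\qquad H_\fkq(z,w)\longrightarrow\int_{\Lambda\bs G}\Psi_2(x)\,dx .$$

It remains to compute these integrals. The first may be taken over $(\ker\kappa)\bs G$. Choose $\gamma_0\in\SL_2(\CO,N)$ with $\kappa(\gamma_0)\neq1$. Left translation by $\gamma_0$ preserves the measure on this space and multiplies $\Psi_1$ by $\kappa(\gamma_0)$. So the first integral is zero.

The second integral may be taken over $\SL_2(\CO,N)\bs G$. Replace $x$ by $xk$ and average over $k$ in the stabilizer of $z$, which is compact and transitive on the sphere of radius $r$ about $z$. The integral becomes
$$\int_{\SL_2(\CO,N)\bs G}(M_r\vartheta)(xz)\,\ov{\vartheta(xz)}\,dx=\pair{M_r\vartheta,\vartheta}_Y .$$
This proves Proposition \ref{prop limit}, and with it Theorems \ref{thm main} and \ref{thm general}. \qed

\subsection{Concluding remarks.}
The quadratic theta function gives the largest of the limits found above. We do not know whether it accounts for the true size of the spectral gap.

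\begin{ques}
Let $\Gamma\subset\SL_2(\CO)$ be geometrically finite with $\delta>1$, and let $\epsilon>0$. Do the new exceptional eigenvalues $s(2-s)$ of $X(\fkp)$ satisfy
$$s\leq\max\bigl(1,\delta-\tfrac12\bigr)+\epsilon$$
for all but finitely many primes $\fkp$?
\end{ques}

By Theorem \ref{thm main}, this bound could not be lowered for any $\Gamma\subset\Lambda$ with $\delta>3/2$.

\begin{thebibliography}{99}

\bibitem{BMS} H. Bass, J. Milnor, J.-P. Serre, \textit{Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem{BGS} J. Bourgain, A. Gamburd, P. Sarnak, \textit{Generalization of Selberg's $3/16$ theorem and affine sieve}, Acta Math. 207 (2011), 255--290.

\bibitem{Bo} L. Bowen, \textit{Free groups in lattices}, Geom. Topol. 13 (2009), 3021--3054.

\bibitem{BS} M. Burger, P. Sarnak, \textit{Ramanujan duals II}, Invent. Math. 106 (1991), 1--11.

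\bibitem{CM} I. Calder\'on, M. Magee, \textit{Explicit spectral gap for Schottky subgroups of $\SL(2,\BZ)$}, arXiv:2303.17950.

\bibitem{CMN} I. Calder\'on, M. Magee, F. Naud, \textit{Spectral gap for random Schottky surfaces}, arXiv:2407.21506.

\bibitem{EGM} J. Elstrodt, F. Grunewald, J. Mennicke, \textit{Groups acting on hyperbolic space}, Springer, 1998.

\bibitem{EO} A. Eskin, H. Oh, \textit{Ergodic theoretic proof of equidistribution of Hecke points}, Ergodic Theory Dynam. Systems 26 (2006), 163--167.

\bibitem{Ga} A. Gamburd, \textit{On the spectral gap for infinite index ``congruence'' subgroups of $\SL_2(\BZ)$}, Israel J. Math. 127 (2002), 157--200.

\bibitem{JN} D. Jakobson, F. Naud, \textit{Resonances and convex co-compact congruence subgroups of $\mathrm{PSL}_2(\BZ)$}, arXiv:1409.2809.

\bibitem{KP} D. Kazhdan, S. J. Patterson, \textit{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984), 35--142.

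\bibitem{Ku1} T. Kubota, \textit{Ein arithmetischer Satz \"uber eine Matrizengruppe}, J. Reine Angew. Math. 222 (1966), 55--57.

\bibitem{Ku2} T. Kubota, \textit{On automorphic functions and the reciprocity law in a number field}, Lectures in Mathematics 2, Kyoto University, 1969.

\bibitem{LP} P. Lax, R. Phillips, \textit{The asymptotic distribution of lattice points in Euclidean and non-Euclidean spaces}, J. Funct. Anal. 46 (1982), 280--350.

\bibitem{Lu} C. Lutsko, \textit{Exceptional eigenvalue density for thin groups}, arXiv:2608.18236.

\bibitem{Ma} M. Magee, \textit{Quantitative spectral gap for thin groups of hyperbolic isometries}, J. Eur. Math. Soc. 17 (2015), 151--187.

\bibitem{Na} M. A. Naimark, \textit{Decomposition of a tensor product of irreducible representations of the proper Lorentz group into irreducible representations III}, Trudy Moskov. Mat. Obshch. 10 (1961), 181--216.

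\bibitem{No} M. Nori, \textit{On subgroups of $\mathrm{GL}_n(\mathbb{F}_p)$}, Invent. Math. 88 (1987), 257--275.

\bibitem{Sa} P. Sarkar, \textit{Generalization of Selberg's $3/16$ theorem for geometrically finite thin subgroups of $\mathrm{SO}(n,1)$}, arXiv:2606.18674.

\bibitem{Se} A. Selberg, \textit{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. VIII, Amer. Math. Soc., 1965, 1--15.

\bibitem{Su} D. Sullivan, \textit{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987), 327--351.

\bibitem{We} B. Weisfeiler, \textit{Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups}, Ann. of Math. 120 (1984), 271--315.

\end{thebibliography}
\end{document}
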